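\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{question}{Question}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\ba}{\mathbf a}
\newcommand{\om}{{\overline m}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\supp}{\operatorname{supp}}

\title{Universally $L^1$ good sequences with arbitrarily large gaps
in every dense set of integers or primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

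\begin{abstract}
Let $A$ be a set of positive integers of positive upper Banach density, or a set of primes of positive upper relative density. We show that $A$ contains a sequence $(n_k)$, with gaps growing as fast as we wish, along which the ergodic averages of every $L^1$ function converge almost everywhere. The density assumption cannot be weakened in either case. For $A=\N$ this contains Buczolich's theorem on universally $L^1$-good sequences with gaps tending to infinity.
\end{abstract}

\section{Introduction}

An increasing sequence $(n_k)$ is \emph{universally $L^1$-good} if
\begin{equation}\label{av}
\frac1N\sum_{k=1}^N f(T^{n_k}x)
\end{equation}
converges almost everywhere for every dynamical system $(X,\Sigma,\mu,T)$ and every $f\in L^1(\mu)$. For the squares and the primes, convergence holds when $f\in L^p$, $p>1$, by work of Bourgain \cite{B2} and Wierdl \cite{W}. It fails in $L^1$, as Buczolich and Mauldin \cite{BM} and LaVictoire \cite{L2} proved.

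Rosenblatt and Wierdl \cite[Conjecture 4.1]{RW} expected the same failure for every sequence of zero Banach density. Buczolich \cite{Bu} refuted this. He constructed a sequence with $n_{k+1}-n_k\to\infty$ for which \eqref{av} tends to $\int f\,d\mu$ in every ergodic system. Further examples followed.

The sequence $\lfloor k^c\rfloor$ is universally $L^1$-good for $c>1$ close to $1$, by Urban and Zienkiewicz \cite{UZ} and Mirek \cite{Mi}, and for $1<c<7/6$ by Krause and Sun \cite{KS}. Random sets of density $n^{-\alpha}$ are good for $\alpha<1/2$ by LaVictoire \cite{L1}, and for $\alpha=1/2$ by Burstein, Catani and Krause \cite{BCK}. Christ \cite{Ch} obtained the weak $(1,1)$ inequality for certain sequences with $n_k\asymp k^m$, for every $m$. These later sequences grow polynomially, and in none of the cited results can the terms be required to lie in a given set.

\begin{question}
How dense must a set of integers, or of primes, be in order to contain a universally $L^1$-good sequence with gaps tending to infinity? How fast can these gaps grow?
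\end{question}

We prove that positive density is enough, that no density tending to zero is enough, and that every rate of growth is possible. The proof gives no upper bound for $n_k$, and it says nothing about subsets of the squares.

There are two main difficulties. First, by \cite[Theorem 3.1]{L2}, a sequence of primes that is equidistributed in the reduced residue classes to every modulus is never universally $L^1$-good. So we have to design a different limit distribution. Second, the Fourier coefficients of a dense set may oscillate from scale to scale, and the averages must converge in spite of this.

In this paper a dynamical system is an invertible measure preserving transformation of a probability space. We do not assume ergodicity. Non-invertible systems are covered by passing to the natural extension, as in \cite{Bu}.

The paper is arranged as follows. Section \ref{main} contains Theorem \ref{thm} and its reduction to a convergence result for bounded functions (Lemma \ref{conv}) and a weak $(1,1)$ inequality (Lemma \ref{weak}).

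In Section \ref{def} we define a class of sequences made of blocks. Each block is a union of equally spaced translates of a random set. The blocks are drawn in a free abelian group and then mapped to $\Z$. No estimate depends on the size of the images of the generators, which is why the gaps can be arbitrary. The use of blocks, with a splitting of $f$ into three ranges of size in each block, is taken from \cite{Bu}. The comparison of a random set with its mean follows Bourgain \cite{B1}.

In Sections \ref{cube} and \ref{weak1} we prove a maximal inequality for a finite martingale model. The decomposition used there is in the spirit of Gundy's, and the exceptional sets formed from sums of supports are as in \cite{UZ,Ch}. In Section \ref{weak2} we pass to dynamical systems by Calder\'on's method.

Section \ref{conv1} gives convergence along all sequences of our class. In Section \ref{conv2} we choose the images of the generators at random, so that $A$ meets the sequence in a regular way. There we use the theorem of Green, Tao and Ziegler on linear equations in primes.

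\section{Main Result}\label{main}

We write $\PP$ for the set of primes and $e(t)=\exp(2\pi it)$. We treat two cases together:
\begin{itemize}
\item $P=\N$, and $A\subset\N$ has positive upper Banach density;
\item $P=\PP$, and $A\subset\PP$ satisfies
$\limsup_{N\to\infty}\#(A\cap[1,N])/\#(\PP\cap[1,N])>0$.
\end{itemize}

\begin{theorem}\label{thm}
Let $A$ be as above and let $\omega:\N\to\N$ be arbitrary. Then $A$ contains a universally $L^1$-good sequence $(n_k)$ with
\[
n_{k+1}-n_k\ge\omega(k)\qquad\text{for all }k.
\]
There is a constant $C$ such that, for every dynamical system, every $f\in L^1(\mu)$ and every $\lambda>0$,
\begin{equation}\label{w11}
\mu\Big\{x:\sup_N\frac1N\sum_{k=1}^N|f(T^{n_k}x)|>\lambda\Big\}\le\frac{C\|f\|_1}{\lambda}.
\end{equation}
The limit of \eqref{av} is $\int f\,d\mu$ in each of the following cases:
\begin{enumerate}
\item[(i)] $T$ is weakly mixing;
\item[(ii)] $A=\PP$ and $T$ is totally ergodic;
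\item[(iii)] $A=\N$ and $T$ is ergodic.
\end{enumerate}
\end{theorem}

For general $A$ the assumption in (i) is needed. To see this, take an eigenfunction with eigenvalue $e(\theta)$ and let $A$ be the set of $n$ with $n\theta$ within $1/10$ of an integer.

In Section \ref{def} we define \emph{admissible} sequences. The theorem is a consequence of two facts about them.

\begin{lemma}\label{conv}
Given $A$ and $\omega$, there is an admissible sequence $(n_k)$ in $P$ with $n_{k+1}-n_k\ge\omega(k)$ such that
\[
\frac1N\sum_{k=1}^N1_A(n_k)f(T^{n_k}x)
\]
converges almost everywhere for every dynamical system and every bounded $f$. For $f=1$ the limit is positive. If $\int f\,d\mu=0$, the limit is zero in cases (i)--(iii).
\end{lemma}

\begin{lemma}\label{weak}
Every admissible sequence satisfies \eqref{w11}.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm}]
We may assume that $\omega$ is increasing. Take the sequence of Lemma \ref{conv} and keep the terms that belong to $A$. The gap condition is preserved. The indices of the remaining terms have positive density, so \eqref{w11} follows from Lemma \ref{weak}. Lemma \ref{conv} gives convergence and the value of the limit for bounded $f$. Banach's principle extends both to $L^1$.
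\end{proof}

A standard category argument shows that the density assumption is sharp.

\begin{proposition}
Let $P=\N$ or $P=\PP$, and let $\varepsilon(N)\to0$. There is a set $A\subset P$ that contains no universally $L^1$-good sequence and satisfies $\#(A\cap[1,N])\ge\varepsilon(N)\,\#(P\cap[1,N])$ for all large $N$.
\end{proposition}

\begin{proof}
Let $A=\bigcup_m\{n\in P:n\le N_m,\ n\equiv1\bmod m!\}$. The density bound holds if $N_m$ grows fast enough. For $P=\PP$ this uses the prime number theorem in progressions.

Suppose that $(n_k)\subset A$ is universally $L^1$-good. Considering rotations, we see that $\lim_N|N^{-1}\sum_{k\le N}e(n_k\theta)|$ exists for every $\theta$. It equals $1$ at every rational $\theta$, and by Parseval's identity it vanishes almost everywhere. It is therefore nowhere continuous, which is impossible for a pointwise limit of continuous functions.
\end{proof}

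\section{Definition of $(n_k)$ and some estimates}\label{def}

Fix an integer $J_0$, sufficiently large in terms of $A$. Constants $C$ may depend on $A$ and $J_0$. Put
\[
J_m=J_0^{2^m},\quad z_m=J_m^4,\quad W_m=\prod_{p\le z_m}p,\quad
M_m=32^m,\quad R_m=z_0^{2^{6m^2}}.
\]
Then $z_{m+1}=z_m^2$, $W_m\le4^{z_m}$ and $W_{m+1}\ge z_m^8W_m$. We identify $\Z/W_m$ with $G_0\times\dots\times G_m$, where $G_0=\Z/W_0$ and $G_i=\Z/(W_i/W_{i-1})$. Let $\eta_i$ be the uniform probability measure on $G_i$. For a signed measure $\rho$, we write $\|\rho\|$ for its total variation and $\widehat\rho(\chi)=\sum_s\rho(s)\chi(s)$.

We use Hoeffding's inequality in the following form. The average of $q$ independent complex random variables of modulus at most one differs from its mean by more than $\varepsilon$ with probability at most $4\exp(-q\varepsilon^2/4)$.

We begin with the distribution of our sequence in residue classes.

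\begin{lemma}\label{sigma}
For $i\ge1$ and $1\le a\le M_i$ there is a probability measure $\sigma_{i,a}$, supported on at most $z_i^2R_i^a$ units of $G_i$, such that
\begin{equation}\label{dec}
\sigma_{i,a}=\eta_i+\zeta_i+\xi_{i,a},\qquad
\|\zeta_i\|\le M_i^{-1},\qquad
\|\widehat\xi_{i,a}\|_\infty^2\le M_i^{-3}R_i^{-a}.
\end{equation}
\end{lemma}

\begin{proof}
Write $k=J_{i-1}$ and $z=z_{i-1}=k^4$. For $-z/2\le t\le1$ let $\upsilon_t$ be the product, over the primes $z<p\le z_i$, of the measures
\[
(1-t)\cdot(\text{uniform on }\Z/p)+t\cdot(\text{uniform on }\Z/p\setminus\{0\}).
\]
These are probability measures, $\upsilon_0=\eta_i$, and $\upsilon_1$ is uniform on the units. If a character $\chi$ is nontrivial at exactly $r$ primes, then $\widehat\upsilon_t(\chi)=t^r\widehat\upsilon_1(\chi)$ and $|\widehat\upsilon_1(\chi)|\le z^{-r}$.

Put $h=k^2/2$ and $t_j=-j^2h$ for $0\le j\le k$. Let $c_j$ be the Lagrange coefficients for which $Q(1)=\sum_jc_jQ(t_j)$ whenever $\deg Q\le k$. For $j\ge1$,
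\[
|c_j|=\frac1{j^2h}\prod_{\substack{1\le r\le k\\ r\ne j}}
\Big(1+\frac1{r^2h}\Big)\frac{r^2}{|r^2-j^2|}
\le\frac4{j^2h}\cdot\frac{2(k!)^2}{(k-j)!\,(k+j)!}\le\frac8{j^2h}.
\]
Hence $\zeta_i=\sum_{j\ge1}c_j(\upsilon_{t_j}-\eta_i)$ satisfies $\|\zeta_i\|\le28/h\le M_i^{-1}$. The Fourier coefficient of $\upsilon_1-\eta_i-\zeta_i$ at $\chi$ is
$\widehat\upsilon_1(\chi)(1-\sum_{j\ge0}c_jt_j^r)$. It vanishes if $r\le k$. If $r>k$, its modulus is at most $2^{-k}$, because $|t_j|\le z/2$.

Let $\varepsilon=\frac12M_i^{-3/2}R_i^{-a/2}$. Since $k=J_0^{2^{i-1}}$ and $\log R_i^{M_i}=2^{6i^2+5i+2}\log J_0$, we have $2^{-k}\le\varepsilon$ for all $i$ and $a$ once $J_0$ is large. Let $\sigma_{i,a}$ be the empirical measure of $z_i^2R_i^a$ independent samples from $\upsilon_1$. The probability that $\|\widehat\sigma_{i,a}-\widehat\upsilon_1\|_\infty>\varepsilon$ is at most $4^{z_i+1}\exp(-z_i^2/(16M_i^3))<1$. Any outcome outside this event gives \eqref{dec}.
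\end{proof}

If $P=\N$, put $\nu_i=\eta_i$ for all $i\ge0$. If $P=\PP$, let $\nu_0$ be the point mass at a unit of $G_0$, and put
\[
\nu_i=\frac1{M_i}\sum_{a=1}^{M_i}\sigma_{i,a}\qquad(i\ge1),
\]
with any measures $\sigma_{i,a}$ as in Lemma \ref{sigma}. The components of $\nu_i$ have very different sizes, and this is what will give the maximal inequality. Multiplication by a unit of $G_i$ preserves all the properties in Lemma \ref{sigma}. We use this freedom in Section \ref{conv2}.

Write $\nu_{\le i}=\nu_{<i+1}=\nu_0\otimes\dots\otimes\nu_i$. In both cases
\begin{equation}\label{gap}
\|\widehat\nu_i-\widehat\eta_i\|_\infty\le2/M_i\qquad(i\ge1).
\end{equation}
If $P=\PP$, induction and the inequality $R_i^{M_i+1}\le R_{i+1}/z_{i+1}^3$ give
\begin{equation}\label{supp}
\#\supp\nu_{<i}\le R_i/z_i^3\qquad(i\ge1).
\end{equation}

Next we define free abelian groups $\Gamma_0\subset\Gamma_1\subset\cdots$ and a homomorphism $\psi$ from their union to $\Z$. Let $\Gamma_0=\Z b_0$ and $\psi(b_0)=1$. We obtain $\Gamma_m$ from $\Gamma_{m-1}$ by adding the \emph{new generators}
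\[
c,\quad d,\quad b_\gamma\ \ (1\le\gamma\le z_m^2),\quad
b'_\alpha,\ b''_\beta\ \ (1\le\alpha,\beta\le J_m).
\]
Their dependence on $m$ is not shown. The rank $D_m$ of $\Gamma_m$ is at most $2z_m^2$, so $D_{m-1}\le2z_m$.

Suppose that $\psi$ is defined on $\Gamma_{m-1}$. Let $B_m=[0,z_m^2W_m)^{D_{m-1}}\subset\Gamma_{m-1}$. For a signed measure $\rho$ on $\Z/W_m$ define a measure on $B_m$ by
\[
F_m[\rho](u)=\frac{W_m\,\rho(\psi(u))}{\#B_m},\qquad\text{and put }F_m=F_m[\nu_{\le m}].
\]
Since $\psi(b_0)=1$, the image of $F_m[\rho]$ under $\psi\bmod W_m$ is $\rho$. In particular $F_m$ is a probability measure.

Choose points $u_{\gamma,j}\in\supp F_m$ for $1\le\gamma\le z_m^2$ and $1\le j\le J_m$. Choose also the values of $\psi$ on the new generators. For $\iota=(t,\gamma,j,\alpha,\beta)$ with $0\le t<z_m^5$, put
\[
v_\iota=td+b_\gamma+jc+b'_\alpha+b''_\beta,\qquad
n_\iota=\psi(u_{\gamma,j}+v_\iota).
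\]
The numbers $n_\iota$, in the lexicographic order of $\iota$, form the $m$th \emph{block}. Those with a fixed $t$ form a \emph{row}. A row has at most $z_m^3$ terms, and the block has between $z_m^7$ and $z_m^8$ terms. The sequence $(n_k)$ lists the blocks $m=1,2,\dots$ in turn.

For $1\le K\le z_m^5$, let $\kappa_{m,K}$ be the uniform probability measure on the points $v_\iota$ with $t<K$. Let $\mu_{m,K}$ be the uniform probability measure on the corresponding points $u_{\gamma,j}+v_\iota$. We call $(n_k)$ \emph{admissible} if it is positive and increasing and if, for every $m$, the values of $\psi$ on the new generators of $\Gamma_m$ are positive multiples of $W_m$ and
\begin{equation}\label{four}
\|\widehat\mu_{m,1}-\widehat\kappa_{m,1}\widehat F_m\|_\infty^2\le1/J_{m-1}.
\end{equation}
The supremum is taken over all characters of $\Gamma_m$. So \eqref{four} does not involve the values of $\psi$ on the new generators.

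\begin{lemma}\label{sample}
If the $u_{\gamma,j}$ are independent with law $F_m$, then \eqref{four} fails with probability at most $1/J_m$.
\end{lemma}

\begin{proof}
It is enough to bound the average over $\gamma$ and $j$ of
$\chi(b_\gamma+jc)(\chi(u_{\gamma,j})-\widehat F_m(\chi))$.
Take a net of characters with mesh $z_m^{-5}W_m^{-1}$ in the coordinates of $\Gamma_{m-1}$ and mesh $z_m^{-2}$ in the coordinates $b_\gamma$ and $c$. Moving $\chi$ to the net changes the average by $O(1/z_m)$. The net has $\exp(O(z_m^2\log z_m))$ points. Both implied constants are absolute. At each point of the net, the average exceeds $\frac12J_{m-1}^{-1/2}$ in modulus with probability at most $4\exp(-z_m^2J_{m-1}/16)$. A union bound finishes the proof.
\end{proof}

\section{Functions on a cube}\label{cube}

Fix $\om\ge1$ and consider $\cB=[0,W_{\om+1})^{D_\om}\subset\Gamma_\om$ with counting measure. For $1\le m\le\om+1$, let $\cP_m$ be the partition of $\cB$ into translates of the cube $[0,W_m)^{D_{m-1}}\subset\Gamma_{m-1}$. Then $\cP_m$ refines $\cP_{m+1}$, and $\psi$ is equidistributed modulo $W_m$ on each cell of $\cP_m$.

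For $0\le l\le m$, let $\cF^l_m$ be the algebra generated by $\cP_m$ and $\psi\bmod W_l$. Let $E^l_m$ be the corresponding conditional expectation. We write an $\cF^l_m$-measurable function as $g(I,r)$, with $I\in\cP_m$ and $r\in\Z/W_l$. A measure $\rho$ on $\Z/W_l$, or on some of its factors $G_i$, acts by
\[
\rho g(I,r)=\sum_s\rho(s)\,g(I,r+s).
\]
For fixed $l$, conditioning on a coarser partition acts only on the variable $I$, so it commutes with $\rho$. For fixed $m$ we have $\eta_lE^l_m=E^{l-1}_m$. We regard $m$ as a time that runs \emph{downwards}. Then $E^l_mg$ is a martingale for each fixed $l$.

A sequence $(U_m)_{m=1}^{\om}$ of functions on $\cB$ is \emph{$(t,L)$-controlled} if there are sets $\Omega_m\in\cF^m_{m+1}$ and functions $V_m\ge0$ such that
\[
|U_m|\le t+V_m\ \text{ off }\Omega_m,\qquad
\#\bigcup_m\Omega_m+\sum_m\|V_m\|_1\le L.
\]
When controlled sequences are added, both parameters add. When we take the maximum of nonnegative sequences with the same $t$, only the values of $L$ add. A term that is undefined for some $m$ is taken to be zero.

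\begin{lemma}\label{mart}
For fixed $l$ and $0<t\le1$, the sequence $(E^l_mg)_{m\ge l}$ is $(t,2\|g\|_1/t)$-controlled.
\end{lemma}

\begin{proof}
Assume $g\ge0$. For $m\ge l$ let $\Omega_m=\{\max_{m<m'\le\om}E^l_{m'}g>t\}$. Let $V_m$ be the restriction of $E^l_mg$ to $\{E^l_mg>t\}\setminus\Omega_m$. These sets are disjoint and belong to $\cF^l_m$. Hence $\sum_m\|V_m\|_1\le\|g\|_1$ and $\#\bigcup_m\Omega_m\le\|g\|_1/t$.
\end{proof}

The next lemma says that $\sigma_{i,a}$ acts like $\eta_i$ on functions of size at most $R_i^a$, at all times simultaneously.

\begin{lemma}\label{flat}
Let $c_m\ge0$ be $\cF^i_m$-measurable for $i\le m\le\om$, and put $\alpha_m=c_i+\dots+c_m$. Suppose that $E^i_m\alpha_m\le2R_i^a$ for all $m$. Then there is an $\cF^i_i$-measurable $\Psi\ge0$ with
\[
\max_m|(\sigma_{i,a}-\eta_i)\alpha_m|\le M_i^{-1}+\Psi,\qquad
\|\Psi\|_1\le6M_i^{-1}\|\alpha_\om\|_1.
\]
\end{lemma}

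\begin{proof}
We omit the subscripts $i,a$ and write $\alpha=\alpha_\om$. The usual energy estimate gives
\[
\|\alpha\|_2^2\le2\sum_m\langle c_m,\alpha_m\rangle
=2\sum_m\langle c_m,E^i_m\alpha_m\rangle\le4R^a\|\alpha\|_1.
\]
Fix a cell of $\cP_i$ and the residues in $G_0,\dots,G_{i-1}$. On the resulting copy of $G_i$, join $0,\alpha_i,\dots,\alpha_\om$ by line segments. On this increasing path choose $0=\beta_0\le\dots\le\beta_M=\alpha$ with $\eta\beta_j=(j/M)\eta\alpha$. Each $\alpha_m$ lies between two consecutive $\beta_j$. Since $\sigma$ is positive, \eqref{dec} gives
\[
|(\sigma-\eta)\alpha_m|\le M^{-1}\eta\alpha+|\zeta|\alpha+\Theta,\qquad
\Theta=\max_j|\xi\beta_j|.
\]
By Parseval's identity,
$\|\Theta\|_2^2\le M\cdot M^{-3}R^{-a}\|\alpha\|_2^2\le4M^{-2}\|\alpha\|_1$.
As $\Theta\le M^{-1}+M\Theta^2$, we can take $\Psi=M^{-1}\eta\alpha+|\zeta|\alpha+M\Theta^2$.
\end{proof}

Our main estimate on $\cB$ is the following.

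\begin{lemma}\label{model}
For $f\ge0$ on $\cB$, the sequence
$U_m=\nu_{\le m}E^m_m(f1_{\{f\le z_m\}})$
is $(C,C\|f\|_1)$-controlled, with $C$ independent of $\om$.
\end{lemma}

\section{Part 1 of the proof of Lemma \ref{weak}}\label{weak1}

In this section we prove Lemma \ref{model}. If $P=\N$, then $U_m\le\eta_0E^0_mf$ and Lemma \ref{mart} applies. So let $P=\PP$.

The algebras $\cF^m_m$ are not nested. We shall bound $U_m$ by a sum of martingales, one for each filtration $(\cF^l_m)_m$, with total mass $O(\|f\|_1)$. This is not yet enough, because weak type bounds cannot simply be added. We must also show that two of these terms are rarely large at the same point and time.

For $1\le i\le m\le\om$ put
\[
h^i_m=\max_{m\le m'\le\om}E^i_{m'}f.
\]
Put also $h^i_m=h^i_i$ for $m<i$, and $h^i_{\om+1}=0$. By Doob's inequality,
\begin{equation}\label{doob}
\#\{h^i_i>\lambda\}\le\|f\|_1/\lambda.
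\end{equation}
Let $\ba=(a_1,\dots,a_\om)$ have independent coordinates, with $a_i$ uniform on $\{1,\dots,M_i\}$. Write
$\sigma^\ba_{\le l}=\nu_0\otimes\sigma_{1,a_1}\otimes\dots\otimes\sigma_{l,a_l}$,
so that $\E\sigma^\ba_{\le l}=\nu_{\le l}$. For a pair $(u,\ba)$ with $u\in\cB$, we call the index $i$ \emph{low}, \emph{active} or \emph{high} at time $m$ according as
\[
h^i_m(u)\le R_i^{a_i},\qquad
R_i^{a_i}<h^i_m(u)\le R_i^{a_i+1},\qquad\text{or}\qquad
h^i_m(u)>R_i^{a_i+1}.
\]
As $m$ decreases, the state can only move from low towards high. We use the following fact repeatedly:
\begin{equation}\label{one}
\text{given $u$ and $m$, the index $i$ is active for at most one value of $a_i$.}
\end{equation}

Let $\tau_l$ be the largest time at which $l$ is not low, with $\tau_l=0$ if there is none. For $0\le i<l$, let $\cT^i_l$ be the set of pairs $(u,\ba)$ such that $\tau_l\ge1$ and, at time $\tau_l$, the following hold: $l$ is active, all indices above $l$ are low, and no index strictly between $i$ and $l$ is high. This condition does not involve $a_1,\dots,a_i$. Write $\cT_l=\cT^0_l$, and let $\cT_0$ be the set of all pairs. We claim that for every $u$ and $i$,
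\begin{equation}\label{types}
\sum_{l>i}\Pr\{(u,\ba)\in\cT^i_l\}\le2.
\end{equation}
Indeed, suppose that $(u,\ba)\in\cT^i_l\cap\cT^i_{l'}$ with $l<l'$, and put $\tau=\max_{j>l}\tau_j$. Then $\tau_{l'}\le\tau<\tau_l$, and $l$ is not high at time $\tau_{l'}$. So $l$ is active at time $\tau$. Since $\tau$ does not depend on $a_l$, this has probability at most $1/M_l$ by \eqref{one}. The sum in \eqref{types} is therefore at most $1+\sum_l1/M_l$.

\medskip\noindent\emph{Step 1: the high indices.}
For $m\ge i$, let $Z^i_m\in\cF^i_m$ consist of the atoms $(I,r)$ such that $h^i_m(I,r+s)>R_i^{a+1}$ for some $a$ and some $s\in\supp(\nu_{<i}\otimes\sigma_{i,a})$. These sets grow as $m$ decreases. By \eqref{supp} and \eqref{doob},
\begin{equation}\label{Z}
\#Z^i_i\le\sum_{a=1}^{M_i}\frac{R_i}{z_i^3}\cdot z_i^2R_i^a\cdot\frac{\|f\|_1}{R_i^{a+1}}\le2^{-i}\|f\|_1.
\end{equation}

We have $U_m=\E\,\sigma^\ba_{\le m}E^m_m(f1_{\{f\le z_m\}})$. From this expression we remove three kinds of pairs, in the following order.
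\begin{itemize}
\item Pairs with $h^i_i(u)>R_i$ for some $i>m$. By \eqref{doob}, the $\ell^1$ norms of their contributions add up over $m$ to at most $\sum_m\sum_{i>m}z_m\|f\|_1/R_i\le\|f\|_1$.
\item Pairs for which some $i\le m$ is high at time $m+1$. Their contribution vanishes off $\bigcup_{i\le m}Z^i_{m+1}$, a set in $\cF^m_{m+1}$.
\item Pairs for which some index is high at time $m$ and none is high at time $m+1$. Each pair has this property for at most one $m$, so the $\ell^1$ norms add up to at most $\|f\|_1$.
\end{itemize}
The removed part is thus $(0,3\|f\|_1)$-controlled.

For a remaining pair, no index is high at time $m$ and all indices above $m$ are low. Let $l$ be the largest active index, or $l=0$ if there is none. Then the pair belongs to $\cT_l$. For $l\le i\le m$, let $\chi^{l,i}_m$ be the indicator of the event that, at time $m$, the index $l$ is active and $l+1,\dots,i$ are low. The first condition is omitted when $l=0$. This indicator is $\cF^i_m$-measurable. The remaining part of $U_m$ is at most
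\begin{equation}\label{rest}
\sum_{l=0}^m\E\,\sigma^\ba_{\le m}\big(\chi^{l,m}_mE^m_m(f1_{\cT_l})\big).
\end{equation}

\medskip\noindent\emph{Step 2: the low indices.}
Fix $\ba$ and $l<i$. Put $g=f1_{\cT_l}$ and
\[
\phi_m=1_{\{h^i_m\le R_i^{a_i}\}}E^i_mg\qquad(m\ge i),\qquad \phi_{i-1}=0.
\]
The functions $c_m=\phi_m-E^i_m\phi_{m-1}$ are nonnegative, and their partial sums satisfy $E^i_m\alpha_m=\phi_m\le R_i^{a_i}$. We apply $E^i_m$ to the conclusion of Lemma \ref{flat} and obtain
\[
\sigma_{i,a_i}\phi_m\le E^{i-1}_mg+M_i^{-1}+E^i_m\Psi,\qquad
\|\Psi\|_1\le6\|f\|_1/M_i.
\]
Since $\chi^{l,i-1}_m$ does not depend on the residue in $G_i$, it follows that
\[
\sigma^\ba_{\le i}(\chi^{l,i}_mE^i_mg)\le
\sigma^\ba_{\le i-1}(\chi^{l,i-1}_mE^{i-1}_mg)+M_i^{-1}+E^i_m(\sigma^\ba_{\le i-1}\Psi).
\]
Use this for $i=m,m-1,\dots,l+1$, sum over $l$, and average over $\ba$. We find that \eqref{rest} is at most
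\[
\nu_0E^0_mf+\sum_{i=1}^m\Big(\frac i{M_i}+E^i_m\Psi_i\Big)+\sum_{l=1}^mU^l_m,
\]
where $\|\Psi_i\|_1\le6i\|f\|_1/M_i$ and
\[
U^l_m=\E\,\sigma^\ba_{\le l}E^l_m(f1_{\cT_l}\chi^{l,l}_m).
\]
The first two terms are $(C,C\|f\|_1)$-controlled by Lemma \ref{mart}, where we take $t=2^{-i}$ for $\Psi_i$.

If we omit $\chi^{l,l}_m$ from $U^l_m$, we get a martingale. By \eqref{types} the masses of these martingales add up to at most $2\|f\|_1$. Hence
\begin{equation}\label{max}
\max_lU^l_m\ \text{ is }(1,4\|f\|_1)\text{-controlled}.
\end{equation}
It remains to pass from the maximum to the sum.

\medskip\noindent\emph{Step 3: the set where $U^i_m$ is large.}
Fix $i\ge1$. For $m\ge i$ put
\[
S_m=\frac1{M_i}\sum_a(\nu_{<i}\otimes\sigma_{i,a})E^i_m(f1_{\{h^i_m>R_i^a\}}).
\]
Then $U^i_m\le S_m$. As $m$ decreases, $S_m$ is a nonnegative submartingale, with $S_{\om+1}=0$ and $\|S_i\|_1\le\|f\|_1$.

An \emph{excursion} begins when $S_m$ exceeds $2^{-i}$ and lasts as long as $S_m>2^{-i-1}$. Let $k_m$ be the number of excursions begun at times $\ge m$. Doob's upcrossing inequality gives $\|k_i\|_1\le2^{i+1}\|f\|_1$. Put $\Omega^i_{\om+1}=\emptyset$ and
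\[
\Omega^i_m=Z^i_m\cup\{k_m>4^i\}\cup\Big\{\max_{m\le m'\le\om}\nu_{<i}E^{i-1}_{m'}f>4^i\Big\}\in\cF^i_m.
\]
These sets grow as $m$ decreases, and by \eqref{Z}
\begin{equation}\label{Om}
\#\Omega^i_i\le4\cdot2^{-i}\|f\|_1.
\end{equation}

Let $Y_m$ be the set of points outside $\Omega^i_m$ that are in an excursion at time $m$. For a given point, the times at which it lies in $Y_m$ form at most $\min(k_i,4^i)$ intervals. Moreover,
\begin{equation}\label{thin}
\eta_i1_{Y_m}\le2\cdot4^{-i}.
\end{equation}
To see this, define $S'_m$ like $S_m$, but with the condition $R_i^a<h^i_m\le R_i^{a+1}$. Off $Z^i_m$ we have $S'_m=S_m$, so $1_{Y_m}\le2^{i+1}S'_m$. By \eqref{one}, $\eta_iS'_m\le M_i^{-1}\nu_{<i}E^{i-1}_mf$. The right-hand side is at most $4^i/M_i$ on every copy of $G_i$ that meets $Y_m$. This proves \eqref{thin}.

\medskip\noindent\emph{Step 4: the terms $U^l_m$, $l>i$, carry little mass to this set.}
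Given $\ba$, let $s$ be random with law $\sigma^\ba_{\le\om}$. For $u\in I\in\cP_i$, let $[u,s]$ be the atom $(I,\psi(u)-s\bmod W_i)$ of $\cF^i_i$. For $l>i$, call $(u,\ba,s)$ \emph{$l$-bad} if $(u,\ba)\in\cT_l$ and there is a time $m\ge l$ at which $l$ is active and
\[
[u,s]\subset Y_m\cup(\Omega^i_m\setminus\Omega^i_{m+1}).
\]
Put
\[
g^{l,i}(I,r)=\E\big[E^l_l(f1_{l\text{-bad}})(I,r+s)\big].
\]
A point outside $\Omega^i_{m+1}$ at which $U^i_m>2^{-i}$ belongs to $Y_m\cup(\Omega^i_m\setminus\Omega^i_{m+1})$. So every triple that contributes to $U^l_m$ at such a point is $l$-bad, and
\begin{equation}\label{meet}
U^l_m\le E^l_mg^{l,i}\quad\text{on }\{U^i_m>2^{-i}\}\setminus\Omega^i_{m+1}.
\end{equation}
We claim that
\begin{equation}\label{bad}
\sum_{l>i}\|g^{l,i}\|_1=\sum_uf(u)\sum_{l>i}\Pr\{(u,\ba,s)\text{ is $l$-bad}\}\le C4^{-i}\|f\|_1.
\end{equation}

Given $u$ and $s$, mark the upper endpoint of each maximal interval of times with $[u,s]\subset Y_m$. Mark also the time at which $[u,s]$ enters $\Omega^i_m$. There are at most $4^i+1$ marked times, and they are independent of $a_l$. The times at which $l$ is active form an interval with upper endpoint $\tau_l$. So for an $l$-bad triple, either $l$ is active at a marked time or $[u,s]\subset Y_{\tau_l}$. By \eqref{one}, the first alternative contributes at most $(4^i+1)\sum_{l>i}M_l^{-1}\|f\|_1\le4^{-i}\|f\|_1$ to \eqref{bad}.

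For the second alternative put
\[
w_m(u)=\sum_{l>i}\Pr\{(u,\ba)\in\cT^i_l,\ \tau_l=m\}.
\]
By \eqref{types}, $\sum_mw_m\le2$. The events in this sum are independent of $a_i$ and $s\bmod W_i$. For a pair in $\cT_l$, the index $i$ is either active or low at time $\tau_l$. By \eqref{one}, the active case contributes at most $2\|f\|_1/M_i$. The low case contributes at most the average over $a\le M_i$ of
\[
\sum_m\langle1_{Y_m},\sigma_{i,a}c_m\rangle,\qquad
c_m=\nu_{<i}E^i_m(fw_m1_{\{h^i_m\le R_i^a\}}).
\]
The partial sums of these $c_m$ satisfy $\|\alpha_\om\|_1\le2\|f\|_1$ and
\[
E^i_m\alpha_m\le2\nu_{<i}(1_{\{h^i_m\le R_i^a\}}E^i_mf)\le2R_i^a.
\]
Let $\Psi$ be given by Lemma \ref{flat}. Over an interval of times, the sum of $(\sigma_{i,a}-\eta_i)c_m$ is at most $2(M_i^{-1}+\Psi)$. Together with \eqref{thin} this gives
\begin{align*}
\sum_m\langle1_{Y_m},\sigma_{i,a}c_m\rangle
&\le\sum_m\langle\eta_i1_{Y_m},c_m\rangle+2\langle\min(k_i,4^i),M_i^{-1}+\Psi\rangle\\
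&\le\big(4\cdot4^{-i}+4\cdot16^{-i}+24\cdot8^{-i}\big)\|f\|_1.
\end{align*}
This proves \eqref{bad}.

\medskip\noindent\emph{Step 5: conclusion.}
Take a point outside $\bigcup_{i\le m}\Omega^i_{m+1}$. List the indices $i\in[1,m]$ with $U^i_m>2^{-i}$ in increasing order, and apply \eqref{meet} to each two consecutive ones. This gives
\[
\sum_{l=1}^mU^l_m\le1+\max_lU^l_m+\sum_i\max_{l>i}E^l_mg^{l,i}.
\]
By \eqref{bad} and Lemma \ref{mart}, the $i$th term of the last sum is $(2^{-i},C2^{-i}\|f\|_1)$-controlled. In view of \eqref{max} and \eqref{Om}, Lemma \ref{model} follows. \qed

\section{Part 2 of the proof of Lemma \ref{weak}}\label{weak2}

Fix an admissible sequence and a dynamical system. A finitely supported measure $\rho$ on $\Gamma_m$ acts on functions on $X$ by
$\rho f=\sum_u\rho(u)f\circ T^{\psi(u)}$. Put
\[
\kappa^*_mf=\max_K\kappa_{m,K}|f|,\qquad \mu^*_mf=\max_K\mu_{m,K}|f|.
\]
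The operators $\kappa_{m,K}$ and $\mu_{m,K}$ are $\kappa_{m,1}$ and $\mu_{m,1}$ followed by the $K$th ergodic average of $T^{\psi(d)}$. So $\kappa^*_m$ and $\mu^*_m$ are of weak type $(1,1)$ with constant $1$. The same holds for the action of $\kappa_m^*$ on $\Gamma_\om$ by translation. By \eqref{four}, the spectral theorem and the $L^2$ maximal ergodic inequality,
\begin{equation}\label{L2}
\Big\|\max_K\big|\big(\chi\cdot(\mu_{m,K}-\kappa_{m,K}*F_m)\big)f\big|\Big\|_2^2\le\frac4{J_{m-1}}\|f\|_2^2
\end{equation}
for every character $\chi$ of $\Gamma_m$.

For $x\in X$ write $f^x(u)=f(T^{\psi(u)}x)$.

\begin{lemma}\label{transfer}
For $m\le\om$ let $f_m\in L^1(\mu)$, and let $\rho_m$ be a signed measure on $\Z/W_m$ with $\|\rho_m\|\le2$. Suppose that $U^x_m=\rho_mE^m_mf^x_m$ is $(t,L(x))$-controlled for almost every $x$. Then for $0<s\le1$,
\[
\mu\Big\{\max_{m\le\om}\kappa^*_mF_m[\rho_m]f_m>t+s\Big\}
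\le\frac2s\Big(\frac1{\#\cB}\int L\,d\mu+8\sum_m\frac{\|f_m\|_1}{z_m}\Big).
\]
\end{lemma}

\begin{proof}
Extend the partitions periodically, so that $U^x_m$ is defined on all of $\Gamma_\om$. Let $\Phi_m$ be the uniform probability measure on $W_m\Gamma_{m-1}\cap B_m$. The value $F_m[\rho_m]f_m(T^{\psi(u)}x)$ is the sum of
\[
\frac{W_m}{\#B_m}\,\rho_m(\psi(v)-\psi(u))\,f^x_m(v)
\]
over $v\in u+B_m$. The value $\Phi_mU^x_m(u)$ is the same sum over $u'+B_m$, where $u'$ is the lowest corner of the $\cP_m$-cell of $u$.

Each of these two boxes consists of $z_m^{2D_{m-1}}$ cubes of side $W_m$, all of the same total weight. Its part outside the other box lies in a proportion at most $D_{m-1}/z_m^2$ of these cubes. So the difference $\Delta^x_m(u)$ of the two values satisfies
\[
\int|\Delta^x_m(u)|\,d\mu(x)\le4D_{m-1}z_m^{-2}\|f_m\|_1\le8\|f_m\|_1/z_m.
\]

Call $u\in\cB$ \emph{interior} if, for every $m\le\om$, the set $u+[0,z_m^5W_m]^{D_m}$ lies in one cell of $\cP_{m+1}$. The proportion of points that are not interior is at most $\sum_mD_mz_m^5W_m/W_{m+1}\le1/2$. On the support of $\kappa_{m,K}*\Phi_m$ the values of $\psi$ are divisible by $W_m$. So for interior $u$, the translate of this support by $u$ lies in the $\cF^m_{m+1}$-atom of $u$.

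Let $\Omega_m$ and $V_m$ control $U^x_m$, and extend $V_m$ by zero. For interior $u\notin\bigcup_m\Omega_m$ we obtain
\[
\kappa^*_mF_m[\rho_m]f_m(T^{\psi(u)}x)\le t+\kappa^*_m\big(\Phi_mV_m+1_\cB|\Delta^x_m|\big)(u).
\]
Hence the number of interior $u$ at which the left-hand side exceeds $t+s$ for some $m$ is at most $s^{-1}(L(x)+\sum_m\|1_\cB\Delta^x_m\|_1)$. Now integrate in $x$ and use the invariance of $\mu$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{weak}]
Let $f\ge0$. For $m\ge2$, a row of block $m$ is shorter than block $m-1$. Completing the last row, we see that every average \eqref{av} is at most $C\sup_m\mu^*_mf$. By homogeneity it is enough to prove that $\mu\{\sup_m\mu^*_mf>C\}\le C\|f\|_1$.

Write $f=f_{1,m}+f_{2,m}+f_{3,m}$, where the three terms are the restrictions of $f$ to
\[
\{f\le J_{m-1}\},\qquad\{J_{m-1}<f\le J_{m+5}\},\qquad\{f>J_{m+5}\}.
\]
Block $m$ has at most $z_m^8=J_{m+5}$ terms. Therefore
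\[
\mu\Big\{\sup_m\mu^*_mf_{3,m}>0\Big\}\le\sum_mJ_{m+5}\,\mu\{f>J_{m+5}\}\le2\|f\|_1.
\]
Next,
\[
\mu\Big\{\sup_m\mu^*_mf_{2,m}>1\Big\}\le\sum_m\|f_{2,m}\|_1\le6\|f\|_1.
\]
By \eqref{L2}, the inequality $\mu^*_mf_{1,m}\le1+\kappa^*_mF_mf_{1,m}$ holds for all $m$ outside a set of measure at most
\[
\sum_m\frac4{J_{m-1}}\int_{\{f\le J_{m-1}\}}f^2\,d\mu\le8\|f\|_1.
\]
Finally, $f_{1,m}\le f1_{\{f\le z_m\}}$. Apply Lemma \ref{model} to $f^x$, and then Lemma \ref{transfer} with $L(x)=C\sum_{u\in\cB}f^x(u)$. Letting $\om\to\infty$, we get
$\mu\{\sup_m\kappa^*_mF_mf_{1,m}>C\}\le C\|f\|_1$.
\end{proof}

\section{Part 1 of the proof of Lemma \ref{conv}}\label{conv1}

The admissible sequence is still arbitrary in this section. Let $\Av_{m,K}$ denote the average over the terms $n$ in the first $K$ rows of block $m$. For a term $n=n_\iota$ write $\widetilde n=\psi(v_\iota)$. Let $\Sigma_l$ be the $\sigma$-algebra of $T^{W_l}$-invariant sets, and put
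\[
\Pi_lf=\sum_{s\bmod W_l}\nu_{\le l}(s)\,\E(f\mid\Sigma_l)\circ T^s.
\]

\begin{lemma}\label{twist}
Let $f$ be bounded. Then $\Pi f=\lim_l\Pi_lf$ exists almost everywhere. For every real sequence $(\vartheta_m)$ and almost every $x$,
\[
\lim_{m\to\infty}\max_K\big|\Av_{m,K}e(\vartheta_m\widetilde n)\big(f(T^nx)-\Pi f(x)\big)\big|=0.
\]
\end{lemma}

\begin{proof}
Assume $|f|\le1$ and fix $l$. For $m>l$ let
$\rho^l_m=\nu_{\le l}\otimes\eta_{l+1}\otimes\dots\otimes\eta_m$. We first show that
\begin{equation}\label{fixed}
\kappa^*_m(F_m[\rho^l_m]f-\Pi_lf)\to0\quad\text{almost everywhere}.
\end{equation}
If $f$ is $T^{W_l}$-invariant, the expression is zero. If $f=g-g\circ T^{W_l}$ with $g$ bounded, then $\Pi_lf=0$, and translating $B_m$ by $W_lb_0$ shows that $|F_m[\rho^l_m]f|\le2\|g\|_\infty/z_m^2$. Functions of these two kinds span a dense subspace of $L^1$. Since $\rho^l_mE^m_m=\nu_{\le l}E^l_m$, Lemmas \ref{mart} and \ref{transfer} show that $\sup_{m>l}\kappa^*_mF_m[\rho^l_m]$ is of weak type $(1,1)$. Also $\kappa^*_m\Pi_lf=|\Pi_lf|$. So \eqref{fixed} holds in general.

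On $\cB$ we have
\[
(\nu_{\le m}-\rho^l_m)E^m_mf^x=\sum_{l<i\le m}E^i_mg_i,\qquad
g_i=\nu_{<i}(\nu_i-\eta_i)E^i_if^x.
\]
By \eqref{gap} and the Cauchy--Schwarz inequality, $\|g_i\|_1\le2\#\cB/M_i$. Lemma \ref{mart}, with $t=2^{-i}$ for $g_i$, shows that this sequence is $(2^{-l},16^{-l}\#\cB)$-controlled. Lemma \ref{transfer} with $s=2^{-l}$, together with \eqref{fixed}, now gives
\begin{equation}\label{tail}
\limsup_m\kappa^*_m(F_mf-\Pi_lf)\le2^{1-l}
\end{equation}
outside a set of measure $C2^{-l}$. So at almost every point \eqref{tail} holds for all large $l$. At such a point $|\Pi_lf-\Pi_{l+1}f|\le2^{2-l}$ for large $l$, and $\Pi f$ exists.

Let $\chi_m$ be the character of $\Gamma_m$ that is trivial on $\Gamma_{m-1}$ and equals $e(\vartheta_m\psi(\cdot))$ on the new generators. Then
$\Av_{m,K}e(\vartheta_m\widetilde n)f\circ T^n=(\chi_m\mu_{m,K})f$.
By \eqref{L2} we may replace this by $(\chi_m\kappa_{m,K})F_mf$, with an error that tends to zero almost everywhere, uniformly in $K$. Since $\Pi_lf$ is $T^{W_l}$-invariant, for $m>l$
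\[
\big|(\chi_m\kappa_{m,K})F_mf-\Pi_lf\cdot\Av_{m,K}e(\vartheta_m\widetilde n)\big|
\le\kappa^*_m(F_mf-\Pi_lf).
\]
Use \eqref{tail} and let $l\to\infty$.
\end{proof}

\section{Part 2 of the proof of Lemma \ref{conv}}\label{conv2}

There are $\delta>0$ and intervals $\cI_q=[H_q,H_q+N_q)$, with $H_q,N_q\to\infty$, such that
\[
\#(A\cap\cI_q)\ge\delta S_q,\qquad\text{where }S_q=\#(P\cap\cI_q).
\]
If $P=\PP$ we take $H_q=N_q$. We assume $J_0\ge100/\delta$.

Besides the prime number theorem in progressions, we need two results about the primes. The first is the restriction estimate of Bourgain \cite{B3}, see also Green \cite{Gr}. If $|F|\le1_{P\cap\cI_q}$, then
\begin{equation}\label{restr}
\int_0^1|\widehat F(\theta)|^3\,d\theta\le CS_q^3/N_q,\qquad
\widehat F(\theta)=\sum_nF(n)e(n\theta).
\end{equation}
For $P=\N$ this follows from Parseval's identity.

The second is the Main Theorem of Green and Tao \cite{GT1}, which is unconditional by \cite{GT2,GTZ}. Let $\phi_1,\dots,\phi_k$ be affine forms on $\Z^D$ with integer coefficients and pairwise linearly independent linear parts. Let $\mathcal K\subset\R^D$ be a compact convex body on which all the linear parts are positive. Then the number of $y\in N\mathcal K\cap\Z^D$ at which all the $\phi_i(y)$ are prime is
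\begin{equation}\label{GT}
\Big(\operatorname{vol}(\mathcal K)\prod_p\beta_p+o(1)\Big)\frac{N^D}{\log^kN}.
\end{equation}
Here $\beta_p$ is $(1-1/p)^{-k}$ times the proportion of $y\bmod p$ at which no $\phi_i$ vanishes.

\begin{lemma}\label{marg}
Let $\ell_1,\dots,\ell_k$ be pairwise linearly independent integer linear forms, positive on a box $\mathcal K$. Let $W=\prod_{p\le w}p$ and $\phi_i=r_i+W\ell_i$, where the $r_i$ are fixed and coprime to $W$. Choose $y$ uniformly among the integer points of $(N/W)\mathcal K$ at which all the $\phi_i$ are prime. Split the coordinates as $y=(y',y'')$, and suppose that $\phi_1,\dots,\phi_{k_0}$ are exactly the forms that depend only on $y'$.

Then the law of $y'$ is within $O(w^{-1/2})+o(1)$, in total variation, of the uniform law on the points of its box at which $\phi_1,\dots,\phi_{k_0}$ are prime. Here $w$ is large, $N\to\infty$, and the implied constant depends only on the $\ell_i$.
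\end{lemma}

\begin{proof}
For $p\le w$ we have $\beta_p=(1-1/p)^{-k}$. For $p>w$ the events $p\mid\phi_i(y)$ are pairwise independent, so $\beta_p=1+O(p^{-2})$. By \eqref{GT}, the proportion of points at which all the forms are prime is $(1+O(1/w)+o(1))\varrho^k$, where $\varrho=(\log N)^{-1}\prod_{p\le w}(1-1/p)^{-1}$.

Let $\varrho^{k-k_0}Q(y')$ be the proportion of $y''$ at which the last $k-k_0$ forms are prime. Apply the same count to the systems with zero, one and two independent copies of $y''$. In each of them the linear parts are still pairwise independent. So, among the $y'$ at which the first $k_0$ forms are prime, both $Q$ and $Q^2$ have mean $1+O(1/w)+o(1)$. The mean of $|Q-1|$ is therefore $O(w^{-1/2})+o(1)$.
\end{proof}

\noindent\emph{Step 1: trigonometric approximation of $1_A$.}
Fix a nonprincipal ultrafilter $\cU$ on the indices $q$. For a uniformly bounded sequence $g=(g_q)$ of functions on $\Z$, let $\cE g$ be the limit along $\cU$ of the average of $g_q$ over $P\cap\cI_q$. The form $\cE(g\overline{g'})$ defines a Hilbert space.

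A \emph{frequency} is a sequence $\theta=(\theta_q)$ in $\R/\Z$. Let $\mathcal A$ be the linear span of the sequences $(e(\theta_qn))_q$, and let $g$ be the orthogonal projection of $1_A$ onto its closure. The space $\mathcal A$ is an algebra closed under conjugation. Taking the real part of a function and truncating it to $[0,1]$ does not increase its distance from $1_A$. So, by the Weierstrass theorem, there are $g^l\in\mathcal A$ for $l\ge1$, with values in $[0,1]$, such that $\|g^l-g\|\le4^{-l}$. Since $1_A-g$ is orthogonal to $\mathcal A$,
\begin{equation}\label{unif}
\lim_\cU\ \sup_{\theta\in\R}\frac1{S_q}\Big|\sum_{n\in P\cap\cI_q}(1_A-g^l_q)(n)e(n\theta)\Big|\le4^{-l}.
\end{equation}

\medskip\noindent\emph{Step 2: the choice of windows and of the $\nu_i$.}
Let $I\subset[0,1)$ be a dyadic interval of length $2^{-m}$, and let $r$ be a unit modulo $W_m$. Choose $s$ with law $\nu_{\le m}$, and then choose uniformly an element of $P\cap(H_q+N_qI)$ congruent to $rs$ modulo $W_m$. Let $\cE_{I,r}$ be the limit along $\cU$ of the corresponding expectations.

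The functional $\cE_{I,r}$ is the average of $\cE_{I',r'}$ over the two halves $I'$ of $I$ and the units $r'$ modulo $W_{m+1}$ that reduce to $r$. Likewise $\cE$ is the average of the functionals with $m=0$. For $P=\PP$ these facts follow from the prime number theorem in progressions. Consider the quantity
\[
\cE_{I,r}1_A-\frac\delta4\sum_l2^l\cE_{I,r}|g^{l+1}-g^l|.
\]
Its average at level $m=0$ is at least $\delta/2$. So there is a nested sequence $(I_m,r_m)$ along which it stays at least $\delta/2$.

Multiply each $\nu_i$ by the $G_i$-component of $r_i$, and use these new measures from now on. Then $r_m$ becomes $1$. Write $\mathcal L_{m,q}$ for the law of the random integer defined above with $I=I_m$ and $r=1$, and write $\cE_m$ for the limit functional. For all $L>m$ we have
\begin{equation}\label{branch}
\cE_m1_A\ge\delta/2,\qquad\sum_{l\le m}2^l\cE_m|g^L-g^l|\le8/\delta.
\end{equation}

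Enumerate the frequencies that occur in the functions $g^l$. For each of them write $\theta_q=\theta_\infty+\vartheta_q$, where $\theta_\infty=\lim_\cU\theta_q$ and the real numbers $\vartheta_q$ tend to $0$ along $\cU$. Call $\theta$ \emph{slow} if $\lim_\cU|\vartheta_q|N_q<\infty$, and \emph{fast} otherwise. Let $x^*$ be the common point of the closures of the $I_m$. Put
\[
\lambda_\theta=\lim_\cU e(\vartheta_q(H_q+x^*N_q))\ \text{ if $\theta$ is slow},\qquad
\lambda_\theta=0\ \text{ if $\theta$ is fast}.
\]

\medskip\noindent\emph{Step 3: a random choice of block $m$.}
Suppose that the earlier blocks have been chosen, and write $J=J_m$. For now we allow twice as many rows, $0\le t<2z_m^5$. We shall choose a small $\varepsilon$, a large $w$, a large $L>m$, and finally $q$ from a suitable member of $\cU$, in this order.

First take the $u_{\gamma,j}$ independent with law $F_m$.

Next we choose residues for $b_\gamma$ and $c$. If $P=\N$, put $W=W_m$ and $\overline b_\gamma=\overline c=0$. If $P=\PP$, put $W=\prod_{p\le w}p$ and choose multiples $\overline b_\gamma,\overline c\in[0,W)$ of $W_m$ as follows. Independently for each prime $z_m<p\le w$, take $\overline c$ uniform modulo $p$. Then take each $\overline b_\gamma$ uniform among the residues for which none of the $J$ numbers
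\[
r_{\gamma,j}=\psi(u_{\gamma,j})+\overline b_\gamma+j\overline c
\]
is divisible by $p$. All the $r_{\gamma,j}$ are then coprime to $W$. We use the same formula for $r_{\gamma,j}$ when $P=\N$.

Let $P=\PP$. Fix the points $u$, a pair $(\gamma,j)$, a prime $z_m<p\le w$ and a residue $r\ne0$ modulo $p$. The event $r_{\gamma,j}\equiv r$ is possible for at least $p-J+1$ values of $\overline c$. Its conditional probability is then $1/(p-J)$, except for at most $J^2/2$ values of $\overline c$ at which two forbidden residues coincide. At those values it is at least $1/p$. So the event has probability at least
\[
\frac1p\Big(\frac{p-J+1}{p-J}-\frac{J^3}{p^2}\Big)\ge\frac1{p-1}-\frac{J^3}{p^3}.
\]
It follows that the law of $r_{\gamma,j}$ modulo $W/W_m$ is within $\sum_{p>z_m}J^3/p^2\le1/J$, in total variation, of the uniform law on the units.

Now take an integer variable $y_0$ and a vector $y$ with one integer coordinate for each new generator. Put
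\[
\psi(b_\gamma)=\overline b_\gamma+W(y_0+y_{b_\gamma}),\qquad
\psi(c)=\overline c+Wy_c,
\]
and $\psi(b)=Wy_b$ for every other new generator $b$. Then
\[
n_\iota=r_{\gamma,j}+W(y_0+\ell_\iota(y)),
\]
where the $\ell_\iota$ are distinct linear forms. So the forms $y_0+\ell_\iota$ are pairwise linearly independent.

Fix a closed box $\mathcal D$ with positive coordinates on which the $\ell_\iota$ are less than $\varepsilon$ and strictly increasing in $\iota$. A small box around a small multiple of the point
\[
y_{b''_\beta}=\beta,\quad y_{b'_\alpha}=\alpha Z,\quad y_c=Z^2,\quad
y_{b_\gamma}=\gamma Z^3,\quad y_d=Z^4
\]
will do, if $Z$ is large. Let $I'$ be $I_m$ with a final segment of length $3\varepsilon$ removed. Given the earlier choices, take $(y_0,y)$ uniformly among the integer points for which
\[
Wy_0\in H_q+N_qI',\qquad Wy\in N_q\mathcal D,\qquad n_\iota\in P\ \text{ for all }\iota.
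\]
Such points exist for large $q$, by \eqref{GT} if $P=\PP$. The earlier choices have only finitely many outcomes, so all our limits in $q$ are uniform in them. For large $q$ the $n_\iota$ lie in $H_q+N_qI_m$ and are increasing. Their gaps, including the gap after block $m-1$, are as large as $\omega$ requires.

We claim that the parameters can be chosen so that the following hold.
\begin{enumerate}
\item[(a)] The law of each $n_\iota$ is within $2/J$ of $\mathcal L_{m,q}$ in total variation.
\item[(b)] Fix $t,\gamma,j$ and write $n_{\alpha\beta}=n_\iota$. Let $F=(1_A-g^L_q)1_{P\cap\cI_q}$. If $\alpha\ne\alpha'$ and $\beta\ne\beta'$, then
\[
|\E\,F(n_{\alpha\beta})F(n_{\alpha\beta'})F(n_{\alpha'\beta})F(n_{\alpha'\beta'})|\le1/J.
\]
\item[(c)] For each fast frequency among the first $m$, and for $\alpha\ne\alpha'$, we have
$|\E\,e(\vartheta_q\psi(b'_\alpha-b'_{\alpha'}))|\le1/J$.
\end{enumerate}

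Let $\ell$ be an integer form with $0\le\ell\le\varepsilon$ on $\mathcal D$. Suppose that we use $x=y_0+\ell(y)$ as a coordinate in place of $y_0$, and impose the range condition on $x$ instead of $y_0$. By \eqref{GT}, applied to the two regions and their intersection, this changes the law by $O(2^m\varepsilon)+o(1)$. After the change we can use Lemma \ref{marg}. For $P=\N$ there is no conditioning, and both steps reduce to counting lattice points.

For (a), take $\ell=\ell_\iota$. Only $n_\iota$ depends on $x$ alone. So $n_\iota$ is nearly uniform among the elements of $P\cap(H_q+N_qI_m)$ congruent to $r_{\gamma,j}$ modulo $W$. Modulo $W_m$, the law of $r_{\gamma,j}$ is $\nu_{\le m}$. Our estimate for its law modulo $W/W_m$ and the prime number theorem in progressions now give (a).

For (c), no $n_\iota$ depends only on $y_{b'_\alpha}$ and $y_{b'_{\alpha'}}$. So this pair is nearly uniform in its box. It remains to use $\vartheta_q\to0$ and $|\vartheta_q|N_q\to\infty$.

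For (b), take $\ell=ty_d+y_{b_\gamma}+jy_c$. The four terms in (b) are the only ones that depend only on $x$ and the coordinates of $b'_\alpha,b'_{\alpha'},b''_\beta,b''_{\beta'}$. With an error of at most $1/(2J)$, we may therefore average over the values of these five variables for which the four terms lie in $P$. There are at least $c_0N_qS_q^4$ such values, where $c_0>0$ does not depend on $L$ or $q$.

For fixed $x$, the sum of the product in (b) is the trace of a product of four matrices. Each of them, or its transpose, is a submatrix of $(F(n+n'))_{n,n'\in\Z}$ with at most $N_q$ rows. Restoring all the columns, we see that the fourth power of its Schatten $4$-norm is at most
\[
N_q\sum_h\Big|\sum_nF(n)F(n+h)\Big|^2=N_q\|\widehat F\|_4^4.
\]
By H\"older's inequality, \eqref{unif} and \eqref{restr}, the sum over all five variables is at most
\[
N_q^2\|\widehat F\|_\infty\|\widehat F\|_3^3\le C4^{-L}N_qS_q^4.
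\]
For large $L$ this proves (b).

\medskip\noindent\emph{Step 4: fixing the block.}
Choose $t_0$ uniformly in $[0,z_m^5)$, independently of everything else. Keep the $z_m^5$ rows starting with row $t_0$. This amounts to adding $t_0\psi(d)$ to every $\psi(b_\gamma)$. For the retained rows $0\le t<z_m^5$, let $\varepsilon_t$ be the supremum over real $\theta$ of the modulus of the average of $F(n)e(n\theta)$ over row $t$.

We claim that, with positive probability, \eqref{four} holds together with
\begin{align}
\Av_{m,z_m^5}1_A&\ge\delta/8,\label{C1}\\
\max_K\Av_{m,K}|g^L_q-g^l_q|&\le C2^{-l}\qquad(l\le m),\label{C2}\\
\sum_t\frac{\varepsilon_t}{t+1}&\le CJ^{-1/4}\log J,\label{C3}\\
\Big|\frac1J\sum_\alpha e(\vartheta_q\psi(b'_\alpha))\Big|&\le CmJ^{-1/2}.\label{C4}
\end{align}
The last inequality is required for the fast frequencies among the first $m$.

By (a) and \eqref{branch}, the left-hand side of \eqref{C1} has mean at least $\delta/4$. So \eqref{C1} holds with probability at least $\delta/8$. By Lemma \ref{sample}, \eqref{four} fails with probability at most $\delta/100$. We check that each of the other three conditions fails with probability at most $\delta/100$, if $C$ is large in terms of $\delta$.

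By (a) and \eqref{branch}, the average of $\sum_{l\le m}2^l|g^L_q-g^l_q|$ over any row has mean at most $10/\delta$. The one-sided Hardy--Littlewood inequality in the variable $t_0$ then gives the bound for \eqref{C2}.

For fixed $t,\gamma,j$, the average of $F(n_{\alpha\beta})e(n_{\alpha\beta}\theta)$ over $\alpha$ and $\beta$ is bounded, for all $\theta$, by $J^{-1}$ times the operator norm of the matrix $(F(n_{\alpha\beta}))$. The fourth power of this bound is at most the average of the product in (b) over all $\alpha,\alpha',\beta,\beta'$. That average has mean at most $3/J$. So $\E\varepsilon_t\le(3/J)^{1/4}$, and Markov's inequality gives the bound for \eqref{C3}.

By (c), the square of the left-hand side of \eqref{C4} has mean at most $2/J$. Markov's inequality and a union bound deal with \eqref{C4}. This proves the claim.

When choosing $q$ we also require, for each of the first $m$ frequencies, that $|\vartheta_q\psi(u)|\le1/m$ for all $u\in B_m$. For the slow ones we require in addition that $\vartheta_qN_q$ and $e(\vartheta_q(H_q+x^*N_q))$ are within $1/m$ of their limits. Fix an outcome as in the claim, and write $q(m)$ and $L(m)$ for the parameters used. By induction we obtain an admissible sequence in $P$ with the required gaps.

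\medskip\noindent\emph{Step 5: convergence.}
Let $|f|\le1$, and let $\theta$ be one of our frequencies. On block $m$,
\[
e(\theta_{q(m)}n)=e(\theta_\infty n)e(\vartheta_{q(m)}\widetilde n)+O(1/m).
\]
Also $\Av_{m,K}e(\vartheta_{q(m)}\widetilde n)\to\lambda_\theta$, uniformly in $K$. For fast $\theta$ this follows from \eqref{C4}, since the average over $\alpha$ factors out. For slow $\theta$ it holds because block $m$ lies in $H_q+N_qI_m$.

Apply Lemma \ref{twist} to the product of $T$ with the rotation by $\theta_\infty$, and to the function $f(x)e(y)$. By the mean ergodic theorem, the limit function in that lemma has the form $f_\theta(x)e(y)$. Moreover $f_\theta=0$ if $T$ is weakly mixing and $\int f\,d\mu=0$. For almost every $x$, uniformly in $K$,
\[
\Av_{m,K}e(\theta_{q(m)}n)f(T^nx)\to\lambda_\theta f_\theta(x).
\]
By linearity, $\Av_{m,K}g^l_{q(m)}(n)f(T^nx)$ converges in the same sense to some $f_l(x)$.

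By the spectral theorem and \eqref{C3},
\[
\Big\|\max_K\big|\Av_{m,K}(1_A-g^{L(m)}_{q(m)})(n)\,f\circ T^n\big|\Big\|_2
\le\sum_t\frac{\varepsilon_t}{t+1}\le CJ_m^{-1/4}\log J_m.
\]
This is summable in $m$. Together with \eqref{C2}, it shows that for almost every $x$ and every $l$,
\[
\limsup_m\max_K\big|\Av_{m,K}1_A(n)f(T^nx)-f_l(x)\big|\le C2^{-l}.
\]
Hence $f_l(x)$ converges, and $\Av_{m,K}1_A(n)f(T^nx)$ tends to the same limit, uniformly in $K$.

An initial segment of $(n_k)$ that ends in block $m$ consists of complete blocks, some complete rows, and at most $z_m^3=z_{m-1}^6$ further terms. Since block $m-1$ has at least $z_{m-1}^7$ terms, these further terms are negligible. So the averages in Lemma \ref{conv} converge almost everywhere to $\lim_lf_l$.

For $f=1$ the limit is at least $\delta/8$, by \eqref{C1}. Now let $\int f\,d\mu=0$. In case (i) all the $f_l$ vanish. In cases (ii) and (iii) every term of the sequence lies in $A$, so the limit is $\Pi f$ by Lemma \ref{twist}. In case (ii) each $\Sigma_l$ is trivial. In case (iii) the measure $\nu_{\le l}$ is uniform, so $\Pi_l$ is the projection onto the $T$-invariant functions. In both cases $\Pi f=0$. This completes the proof of Lemma \ref{conv}. \qed

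\end{document}
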